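\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathcal F}

\title[Deques and parallel stacks]{Permutations sortable by a deque or by two parallel stacks: exact asymptotics and scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer the asymptotic form of Knuth's question (1968) on the number of permutations of length $n$ which can be sorted with a double-ended queue. This number is asymptotic to a constant times $\mu^n n^{-3/2}$, and the corresponding number for two parallel stacks is asymptotic to a constant times $\mu^n n^{-1-\pi/\theta}$. Here $\mu=(1-\sec\theta)^2$, and $\theta$ is the unique root of an explicit equation. This proves predictions of Elvey Price and Guttmann (2017). We show that $\pi/\theta$ is irrational and deduce that neither generating function is D-finite. We also prove that, for a uniformly random permutation produced by two parallel stacks, the pair of stack heights converges after rescaling to a Brownian excursion in the quadrant with correlation $-\cos\theta$.
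\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider words in the four letters $I_1,I_2,O_1,O_2$, read as instructions for a machine with two stacks. The items $1,\dots,n$ arrive in increasing order. The \emph{push} $I_j$ places the next item on stack $j$, and the \emph{pop} $O_j$ sends the top item of stack $j$ to the output. The \emph{path} of a word starts at $0\in\ZZ^2$; the letter $I_j$ raises its $j$th coordinate by one and $O_j$ lowers it by one. A word is \emph{complete} if its path stays in the closed first quadrant and ends at $0$.

A complete word with $2n$ letters outputs a permutation. Let $s_n$ be the number of permutations obtained in this way. Let $d_n$ be the analogous number when the two stacks are replaced by a \emph{deque}, a list which allows insertion and removal at both ends. By passing to inverses, $s_n$ and $d_n$ also count the permutations which these machines can sort. We write
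\[
S(z)=\sum_{n\ge0}s_nz^n=1+z+2z^2+6z^3+23z^4+\cdots,\qquad D(z)=\sum_{n\geq 0}d_nz^n .
\]

Knuth \cite[Section 2.2.1]{Knu} showed that one stack gives the Catalan numbers, and asked for $d_n$. Parallel stacks were studied soon afterwards by Even and Itai \cite{EI} and Pratt \cite{Pra}. Numerical bounds on the two growth rates are proven in \cite{AAL}. Albert and Bousquet-M\'elou \cite{AB} characterized $S$ by functional equations which involve quadrant loops with a weight on certain corners. The relevant weight is negative, and their description of the growth rate is conditional on conjectures about these loops. Elvey Price and Guttmann \cite{EG} expressed $D$ in terms of $S$. From series analysis they predicted that $s_n$ and $d_n$ behave like constants times $\mu^n n^{-2.473\dots}$ and $\mu^nn^{-3/2}$, with $\mu\approx 8.281402207$. Elvey Price \cite{EP} then proved that the two growth rates are equal. To our knowledge, the value of the growth rate, both exponents, and the D-finiteness of $S$ and $D$ have remained open. This paper settles these questions.

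Complete words are the words with empty reduction in Sheffield's inventory model \cite{She} without flexible orders. Counting permutations rather than words introduces a non-local weight, much as flexible orders do. Gwynne and Sun \cite{GS} proved that Sheffield's walk, conditioned on empty reduction, converges to a correlated Brownian excursion in the quadrant. They avoid a direct analysis of the non-local rule by finding one large piece of the word which carries its macroscopic shape and has a more tractable law. To control this piece they use that the conditioning has polynomial cost, so that superpolynomial estimates for independent symbols survive it.

We follow the same plan. Our large piece is a connected component of the matching between pushes and pops. We construct a random walk with independent steps whose excursions are built from the same components, with proportional weights, and we pass information from the walk to the large component and from there to permutations. The re-rooting symmetry used in \cite{GS} to locate the large piece is not available here. We sum instead over a marked vertex in the tree of components.

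The decomposition into components, and its use to compare permutations with quadrant loops, come from \cite{AB}. What is new in our comparison is that all weights are positive. Transfers through a giant core are familiar for planar maps \cite{BFSS,AW,Add}. The equation for $\theta$ is obtained by the kernel method \cite{FIM}, and the use of an irrational exponent to exclude D-finiteness follows \cite{BRS}.

\subsection{Notation and preliminaries}

\subsubsection{Basic notation}
We write $A\preceq B$ for $A=O(B)$. A quantity is \emph{negligible in $x$} if it is $O(x^{-j})$ as $x\to\infty$ for every $j$.

For a word $\omega$, let $\Gamma_\omega:[0,1]\to\RR^2$ be its path, interpolated linearly and run at constant speed. The \emph{height} of $\omega$ is the maximum of the sum of the two coordinates of $\Gamma_\omega$. On $C([0,1],\RR^2)$ we use the Skorokhod metric
\[
\inf_\tau\big(\|\Gamma-\Gamma'\circ\tau\|_\infty+\|\tau-\mathrm{id}\|_\infty\big),
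\]
where $\tau$ ranges over increasing homeomorphisms of $[0,1]$. It induces the uniform topology, and it is unchanged if all continuous non-decreasing surjections $\tau$ are allowed. A \emph{test function} is a bounded Lipschitz function for this metric.

\subsubsection{Stacks, deques and walks in the quadrant}
In a complete word, the push and the pop of the same item form an \emph{arch}. Two arches \emph{cross} if their endpoints interlace. The \emph{components} of the word are the connected components of this crossing relation. A \emph{peak} is a push immediately followed by a pop. A complete word is \emph{eager} if each of its peaks is an arch, i.e.\ it has no factor $I_1O_2$ or $I_2O_1$.

\begin{lem}[{\cite[Section 2]{AB}}]\label{lem-canonical}
Each permutation counted by $s_n$ is produced by exactly one eager word in which every component begins with $I_1$.
\end{lem}

Exchanging the two stacks within a component changes neither the arches nor the output. Hence $s_n$ is the sum of $2^{-\#\text{components}}$ over all eager words with $n$ arches.

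\begin{lem}[\cite{EG}]\label{lem-deque}
With $\Delta:=1-4(1+z)S+4(1-z)^2S^2$, we have
\[
2D=2+z+2z(1-z)S-z\sqrt\Delta,\qquad S=\frac{(D-1)(D-1-z)}{2z(D-1-zD)} .
\]
\end{lem}

Let $\mathbf e^\theta$ be the Brownian excursion of duration one in the first quadrant, from $0$ to $0$, for a Brownian motion with unit variances and correlation $-\cos\theta$; see \cite{DuW} and \cite[Section 2]{GS}.

\begin{lem}[{\cite[Theorem 6]{DW}, \cite[Theorem 4]{DuW}}]\label{lem-cone}
Consider a random walk from $0$ whose step distribution is centered, has exponential tails, and charges every point of $\ZZ^2$. Suppose its coordinates have equal variances and correlation $-\cos\theta$. The probability that the walk stays in the closed quadrant for $k$ steps and is at $0$ at time $k$ is asymptotic to $Ck^{-1-\pi/\theta}$ for some $C>0$. Given this event, the walk, with time scaled by $k$ and space by $k^{1/2}$, converges in law to a positive constant times $\mathbf e^\theta$.
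\end{lem}

\subsection{Statements of main results}

For $\theta\in(\pi/2,\pi)$ put
\[
\varphi(v):=\frac{(\cosh v-1)(\cosh v-\cos\theta)}{(\cosh v+1)(\cosh v+\cos\theta)},\qquad
J(\theta):=\frac1\theta\int_{-\infty}^\infty\frac{\varphi'(v)}{\sinh(\pi v/\theta)}\,dv .
\]

\begin{thm}\label{thm-count}
The equation
\begin{equation}\label{eqn-theta}
J(\theta)=-\cos\theta\,\sin^2(\theta/2)\tan(\theta/2)
\end{equation}
has exactly one solution $\theta\in(\pi/2,\pi)$, and this solution lies in $(2\pi/3,3\pi/4)$. With $\mu:=(1-\sec\theta)^2$, there are constants $C_S,C_D>0$ such that
\[
s_n\sim C_S\,\mu^nn^{-1-\pi/\theta}\qquad\text{and}\qquad d_n\sim C_D\,\mu^nn^{-3/2}.
\]
\end{thm}

The estimate of $\mu$ in \cite{EG} corresponds to $\theta\approx2.1324$ and $\pi/\theta\approx1.473$. At this value both sides of \eqref{eqn-theta} are approximately $0.739$. No numerical computation enters our proofs.

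\begin{thm}\label{thm-dfinite}
The number $\pi/\theta$ is irrational. Neither $S$ nor $D$ is D-finite. Equivalently, neither $(s_n)$ nor $(d_n)$ satisfies a non-trivial linear recurrence with polynomial coefficients.
\end{thm}

\begin{thm}\label{thm-limit}
Choose uniformly one of the $s_n$ permutations produced by two parallel stacks, and let $\omega_n$ be uniform among the eager words which produce it. Then $n^{-1/2}\Gamma_{\omega_n}$ converges in law, in the uniform topology, to a positive constant times $\mathbf e^\theta$, with $\theta$ as in Theorem~\ref{thm-count}.
\end{thm}

\subsection{Outline}

In Section~\ref{sec-barred} we introduce barred words, which are excursions of a random walk with a parameter $\beta$, and compute their total weight. In Section~\ref{sec-trees} we encode barred words and eager words by trees whose labels are components with marked gaps, called frames. Equation~\eqref{eqn-theta} is the condition under which the two trees give proportional probabilities to all large frames. In Section~\ref{sec-large} we show that a large tree has a single large frame, which determines the shape of the word. Section~\ref{sec-irrational} proves irrationality and can be read on its own. In Section~\ref{sec-conclusion} we recover the law of a large frame from the barred model by deconvolution, and deduce the three theorems.

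\section{Barred words and the critical parameter}\label{sec-barred}

For $\beta\in(0,1/2)$ set
\begin{equation}\label{eqn-param}
t:=\beta^2,\quad w:=(1-2\beta)^2,\quad r:=\frac{\beta}{1-2\beta},\quad \theta:=\arccos\frac{-\beta}{1-\beta},\quad\lambda:=\frac\pi\theta\in(1,2).
\end{equation}
The map $\beta\mapsto\theta$ is a bijection onto $(\pi/2,\pi)$, and $1/t=(1-\sec\theta)^2$.

A \emph{barred word} is a complete word into which any number of bars have been inserted, possibly at the ends, so that no push is immediately followed by a pop. Bars do not count as letters and do not move the path. A string of letters and bars has \emph{weight} $\beta^{\#\text{letters}}w^{\#\text{bars}}$. Let $W$ be the total weight of all barred words, including the empty one. This section proves the following.

\begin{prop}\label{prop-beta}
We have $\beta W=\cot(\theta/2)J(\theta)$, and \eqref{eqn-theta} is equivalent to
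\begin{equation}\label{eqn-critical}
2(1-\beta)^2W=1 .
\end{equation}
This equation has a solution. Every solution satisfies $1/3<\beta<2/5$, and hence $4/3<\lambda<3/2$.
\end{prop}

\subsection{Rounds}

A \emph{round} is a string of pushes, then one bar, then a string of pops. Either string may be empty. A barred word with $k$ bars is a concatenation of $k$ rounds in a unique way. The total weight of all rounds is $w/(1-2\beta)^2=1$, so the weights define a probability measure on rounds.

The displacement of a random round is $A-A'$, where $A,A'$ are independent with generating function $(1-2\beta)/(1-\beta x-\beta y)$. Each coordinate of $A$ has mean $r$ and variance $r+r^2$, and their covariance is $r^2$. So a round has $4r$ letters on average, and the coordinates of its displacement have correlation $r/(1+r)=-\cos\theta$. During a round each coordinate is smallest at the beginning or at the end. Therefore the total weight $e_k$ of the barred words with $k$ bars is the probability in Lemma~\ref{lem-cone}, and
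\begin{equation}\label{eqn-ek}
e_k\sim Ck^{-1-\lambda},\qquad W=\sum_{k\geq0}e_k<\infty .
\end{equation}

Call a concatenation of rounds \emph{$x$-tame} if its height is at most $x^{3/5}$, each round has at most $x^{1/5}$ letters, and every prefix satisfies
\[
|\#\text{letters}-4r\,\#\text{bars}|\le\tfrac12x^{3/5}.
\]

\begin{lem}\label{lem-tame}
For fixed $K>0$, the total weight of the concatenations of at most $Kx$ rounds which are not $x$-tame is negligible in $x$.
\end{lem}
\begin{proof}
The rounds are independent and their lengths have exponential tails. Apply the Chernoff bound and a union bound.
\end{proof}

\subsection{The Green function at the corner}

\begin{proof}[Proof of Proposition~\ref{prop-beta}]
Let $G_{ij}$ be the expected number of visits to $(i,j)$ by the walk of rounds, started from $0$ and killed on leaving the quadrant. The steps are symmetric, so time reversal and the strong Markov property give $G_{ij}\le G_{00}=W$. Thus $G(x,y):=\sum G_{ij}x^iy^j$ converges for $|x|,|y|<1$. A concatenation of rounds is empty, or ends with a bar, or ends with a pop. Hence
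\[
G(x,y)=1+\frac{w\,G(x,y)}{1-\beta x-\beta y}+\beta\frac{G(x,y)-G(0,y)}x+\beta\frac{G(x,y)-G(x,0)}y .
\]
Let $R(x):=\beta xG(x,0)=\beta xG(0,x)$, so that $R'(0)=\beta W$. For $0<|x|,|y|<1$ we obtain
\begin{equation}\label{eqn-kernel}
R(x)+R(y)=xy\qquad\text{whenever}\qquad(1-\beta x-\beta y)(1-\beta/x-\beta/y)=w .
\end{equation}
The condition in \eqref{eqn-kernel} can be written $(1-x)^2/x+(1-y)^2/y=\beta(x-y)^2/(xy)$. It is satisfied by $x=\xi(u)$, $y=\xi(\theta-u)$, where
\[
\xi(u):=\frac{\cos u-\cos(\theta/2)}{\cos u+\cos(\theta/2)} .
\]
Indeed, with $c_1=\cos u$ and $c_2=\cos(\theta-u)$ it becomes $c_1^2+c_2^2-2\cos^2(\theta/2)=\beta(c_1-c_2)^2$. By \eqref{eqn-param}, this is the identity $c_1^2+c_2^2-2c_1c_2\cos\theta=\sin^2\theta$.

On the strip $|\operatorname{Re}u|\le\theta/2$ we have $\operatorname{Re}\cos u\geq\cos(\theta/2)\cosh(\operatorname{Im}u)$, so $e^{-|\operatorname{Im}u|}\preceq1-|\xi(u)|$. Thus $\operatorname{Re}R(\xi(u))$ is harmonic near the closed strip and is $O(e^{|\operatorname{Im}u|})$ on it. For $u=\theta/2+iv$ we have $\xi(\theta-u)=\overline{\xi(u)}$ and $|\xi(u)|^2=\varphi(v)$. Since $\xi$ is even, \eqref{eqn-kernel} shows that the boundary values are $\varphi(v)/2$ on both sides. As $\lambda>1$, the Phragm\'en--Lindel\"of principle identifies the function with its Poisson integral:
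\[
R(\xi(\theta/2-\epsilon))=\frac1{2\theta}\int_\RR\frac{\sin(\lambda\epsilon)\cosh(\lambda v)}{\sinh^2(\lambda v)+\sin^2(\lambda\epsilon)}\,\varphi(v)\,dv,\qquad 0<\epsilon<\theta .
\]
Divide by $\epsilon$ and let $\epsilon\to0$, using $\xi(\theta/2-\epsilon)\sim\frac\epsilon2\tan(\theta/2)$ and $\varphi(v)\preceq v^2$. An integration by parts then gives $\beta W\tan(\theta/2)=J(\theta)$. Since $\beta/(2(1-\beta)^2)=-\cos\theta\sin^2(\theta/2)$, equations \eqref{eqn-theta} and \eqref{eqn-critical} are equivalent. The formula also shows that $W$ is continuous in $\beta$.

We have $e_k>w^k$ for $k\ge1$, so $W>1/(1-w)$. Hence $2(1-\beta)^2W>(1-\beta)/(2\beta)\ge1$ for $\beta\le1/3$.

For an upper bound, note that a round which brings the walk to $0$ can be prolonged by any non-empty string of pops, and it then ends outside the quadrant. These strings have total weight $2\beta/(1-2\beta)$, and the original round can be recovered from the prolonged one. So the walk returns to $0$ before being killed with probability at most $1-2\beta$, and $W\le1/(2\beta)$. Hence $2(1-\beta)^2W\le(1-\beta)^2/\beta<1$ for $\beta\geq2/5$.

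Solutions therefore exist, and they all lie in $(1/3,2/5)$. For such $\beta$ we have $-\cos\theta\in(1/2,2/3)$, so $\theta\in(2\pi/3,3\pi/4)$.
\end{proof}

For the rest of the paper we fix a solution $\beta$ of \eqref{eqn-critical}. By \eqref{eqn-param}, this means that
\begin{equation}\label{eqn-W}
1/W=1+w-2t .
\end{equation}

\section{Trees of components}\label{sec-trees}

In this section we encode both kinds of words by subcritical Galton--Watson trees, and we show that their large labels are regular.

\subsection{Frames}

Let $\omega$ be a non-empty complete word and let $c=c_1\dots c_{2m}$ be the component of its first letter. Any other arch crosses no arch of $c$. Since $c$ is connected and contains the first letter, such an arch encloses no letter of $c$. Hence
\[
\omega=c_1\omega_1c_2\omega_2\dots c_{2m}\omega_{2m}
\]
for unique complete words $\omega_i$. Conversely, any connected $c$ and any complete $\omega_i$ can occur. The peaks of $\omega$ are the peaks of the $\omega_i$ and the peaks $c_ic_{i+1}$ of $c$ for which $\omega_i$ is empty.

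We call the position after $c_i$ a \emph{slot}. A \emph{frame} $f$ is a connected complete word in which some slots are declared \emph{open}. We write $m=m(f)$ for its number of arches and $N=N(f)\le2m$ for its number of open slots. A frame is \emph{proper} if the slot inside each peak is open. Let $\FF$ be the set of proper frames with $m\geq2$. When $m\ge2$, no peak of a frame is an arch. This gives two unique decompositions.
\begin{enumerate}
\item A non-empty eager word consists of a frame, which is in $\FF$ or has $m=1$, with a non-empty eager word in each open slot.
\item A non-empty barred word consists either of $b\ge1$ bars alone, or of $b\geq0$ bars followed by a proper frame with a non-empty barred word in each open slot.
\end{enumerate}

Put $\Phi(z,X):=\sum_{f\in\FF}z^m(X-1)^N$. Let $\Phi,\Phi_z,\Phi_X$ denote this series and its termwise partial derivatives at $(t,W)$. The second decomposition gives
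\begin{equation}\label{eqn-barred}
(1-w)W=1+2tW(W-1)+\Phi .
\end{equation}
Combining this with \eqref{eqn-W}, we get
\begin{equation}\label{eqn-eager}
W-1=tW^2+\tfrac12\Phi .
\end{equation}

For any frame let $\nu(f):=t^m(W-1)^{N-1}$. We define two Galton--Watson trees with i.i.d.\ labels, in which a vertex has one child for each open slot of its label. Each label also has a \emph{size} $\sigma$.
\begin{itemize}
\item In the \emph{eager model}, the label is a frame $f$ which is in $\FF$ or has $m=1$. It has probability $\nu(f)/2$ and size $\sigma=m$.
\item In the \emph{barred model}, the label is either a pair $(b,f)$ with $b\ge0$ and $f$ proper, which has probability $w^b\nu(f)$, or a string of $b\geq1$ bars, which has probability $w^b/(W-1)$ and $m=N=0$. In both cases $\sigma=b$.
\end{itemize}
These are probability measures by \eqref{eqn-eager} and \eqref{eqn-barred}. In either model, let $\kappa:=\EE N$, let $T$ be the sum of the sizes of all labels, and let $\omega$ be the word encoded by the tree. We use subscripts $E$ and $B$ when the model needs to be specified.

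\begin{lem}\label{lem-trees}
Both trees are subcritical, and
\begin{equation}\label{eqn-kappa}
2\kappa_E=2t+(1-w)\kappa_B .
\end{equation}
We have $S(t)=W$, and for $n\geq1$,
\[
\PP_E(T=n)=\frac{s_nt^n}{W-1},\qquad\PP_B(T=n)=\frac{e_n}{W-1}.
\]
Given $T=n$, the word $\omega$ has the law of $\omega_n$ in the eager model. In the barred model it has the law of $n$ independent rounds conditioned to form a barred word.
\end{lem}
\begin{proof}
In a finite tree the numbers $N-1$ sum to $-1$. So each non-empty barred word has probability equal to its weight divided by $W-1$. Likewise, an eager word with $n\geq 1$ arches has probability $t^n2^{-\#\text{components}}/(W-1)$. With Lemma~\ref{lem-canonical}, this gives the stated laws.

The barred tree is thus a.s.\ finite, and $\EE_BT<\infty$ by \eqref{eqn-ek}. Since $\EE_BT=\EE_Bb+\kappa_B\EE_BT$, we get $\kappa_B<1$. From the definitions, $\kappa_E=2tW+\Phi_X/2$ and $(1-w)\kappa_B=4tW-2t+\Phi_X$. This proves \eqref{eqn-kappa}, so $\kappa_E<1$. The eager tree is therefore a.s.\ finite, which means that $S(t)=W$.
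\end{proof}

\subsection{Regularity of large frames}

From now on we view $\nu$ as a finite measure on $\FF$. Let $L$ be the number of letters of $\omega$. In the barred model, Lemma~\ref{lem-tame} and the Cauchy--Schwarz inequality give
\[
\EE_B[(L-4rT)^2;T=k]\preceq k^{6/5}e_k+(\text{a term negligible in }k).
\]
Since $\lambda>6/5$, the variable $L-4rT$ has finite variance. Define
\[
a:=\tfrac12\EE_B[4rT-L].
\]

For a frame $f$, let $\tau_i$ be the number of its letters before the $i$th open slot, and put $\tau_{N+1}=2m$. We say that $f$ is \emph{$x$-regular} if its height is at most $x^{3/5}$ and
\[
|\tau_i-2a(i-1)|\le x^{3/5},\qquad 1\le i\le N+1 .
\]

\begin{lem}\label{lem-regular}
The $\nu$-measure of the frames with $m\le x$ which are not $x$-regular is negligible in $x$. Moreover $a\geq1/2$.
\end{lem}
\begin{proof}
Let $f\in\FF$ have $m\le x$. The barred tree has root label $(0,f)$ with probability $\nu(f)$. Condition on this, and let $T_j$ and $L_j$ count the bars and letters in the $j$th open slot. By the inequalities of Markov and Kolmogorov, there is a constant $K$ such that with probability at least $1/2$,
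\[
T\le Kx\qquad\text{and}\qquad\max_{i\le N}\Big|\sum_{j\le i}(L_j-4rT_j+2a)\Big|\le Kx^{1/2}.
\]
The prefix of $\omega$ before the $i$th open slot (all of $\omega$, if $i=N+1$) has $\tau_i+\sum_{j<i}L_j$ letters and $\sum_{j<i}T_j$ bars. Also, the height of $f$ is at most that of $\omega$. So for large $x$, if the displayed event occurs and $\omega$ is $x$-tame, then $f$ is $x$-regular. The first claim now follows from Lemma~\ref{lem-tame}.

If only finitely many $f\in\FF$ were $m(f)$-regular, the first claim would give $\EE_BN^2<\infty$. By subcriticality we would have $\EE_BT^2<\infty$, contradicting \eqref{eqn-ek}. So there are arbitrarily large frames with $|m-aN|\le m^{3/5}$. As $N\le2m$, this forces $a\geq1/2$.
\end{proof}

Call a label \emph{regular} if it contains a frame $f\in\FF$ which is $m(f)$-regular and, in the barred model, $b\le m(f)^{3/5}$. By Lemma~\ref{lem-regular},
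\begin{equation}\label{eqn-irregular}
\PP(N+\sigma\geq x,\ \text{the label is not regular})\quad\text{is negligible in }x .
\end{equation}
For large regular labels, $m=aN+O(N^{3/5})$.

We also record that, in both models,
\begin{equation}\label{eqn-height}
\PP\big(T\le x,\ \omega\text{ has height greater than }x^{3/5}\log^2x\big)\quad\text{is negligible in }x .
\end{equation}
In the barred model this follows from Lemma~\ref{lem-tame}. In the eager model, the height of $\omega$ is at most the largest sum of heights of frames along a line of descent. By subcriticality, there are more than $\log^2x$ generations with negligible probability. Since the expected number of vertices is finite, Lemma~\ref{lem-regular} bounds the heights of all frames with $m\le x$ in the tree, outside an event of negligible probability.

\section{Existence of a large frame}\label{sec-large}

\subsection{Statement and preliminary bounds}

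In this section we express the law of a large word in terms of its largest frame. For a test function $F$ and $x>0$, define a signed measure on $\RR$ by
\[
\Lambda_x^F:=x^{1+\lambda-1/\lambda}\sum_{f\in\FF,\ N\geq x/2}\nu(f)\,F(N^{-1/2}\Gamma_f)\,\delta_{(N-x)/x^{1/\lambda}} .
\]
This measure does not depend on the model. Put $M:=a+\EE T$ in the eager model and $M:=\EE T$ in the barred model. In both cases, large regular labels satisfy
\begin{equation}\label{eqn-M}
\sigma+N\,\EE T=MN+O(N^{3/5}).
\end{equation}

\begin{prop}\label{prop-large}
Consider either model, and assume that
\begin{equation}\label{eqn-tail}
\PP(T>y)\sim Cy^{-\lambda}\quad\text{for some }C>0 .
\end{equation}
There are a constant $c>0$ and a $\lambda$-stable density $g$ such that for each test function $F$, as $n\to\infty$ with $x=n/M$,
\[
\EE\big[F(x^{-1/2}\Gamma_\omega);T=n\big]=c\,x^{-1-\lambda}\Big(\int g(-My)\,\Lambda_x^F(dy)+o(1)\Big).
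\]
\end{prop}

We first list consequences of \eqref{eqn-tail} for a sum $\Sigma_N$ of $N$ independent copies of $T$. The law of $T$ has span one, so Gnedenko's local limit theorem \cite[\S50]{GK} gives a continuous $\lambda$-stable density $g$ with
\begin{equation}\label{eqn-llt}
\sup_j\Big|N^{1/\lambda}\PP(\Sigma_N=j)-g\Big(\frac{j-N\EE T}{N^{1/\lambda}}\Big)\Big|\to0 .
\end{equation}
Truncating the summands at $y$ and applying Chebyshev's inequality gives
\begin{equation}\label{eqn-ld}
\PP(|\Sigma_N-N\EE T|\geq y)\preceq Ny^{-\lambda}.
\end{equation}
If $\Sigma_N=j$, one of the two halves of the sum deviates from its mean by at least $|j-N\EE T|/2$. Applying \eqref{eqn-ld} to that half and \eqref{eqn-llt} to the other, we get
\begin{equation}\label{eqn-lld}
\PP(\Sigma_N=j)\preceq N^{-1/\lambda}\Big(1+\frac{|j-N\EE T|}{N^{1/\lambda}}\Big)^{-\lambda}.
\end{equation}
In particular $g(y)\preceq(1+|y|)^{-\lambda}$.

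The barred model satisfies \eqref{eqn-tail}, by \eqref{eqn-ek}. This yields an unconditional bound on $\nu$.

\begin{lem}\label{lem-window}
We have $\nu(y\le N\le y+y^{1/\lambda})\preceq y^{1/\lambda-1-\lambda}$. In both models, $\PP(N+\sigma\ge y)\preceq y^{-\lambda}$ and $\EE T<\infty$.
\end{lem}
\begin{proof}
Suppose the barred tree has root label $(0,f)$ with $N$ in the given interval. By \eqref{eqn-ld}, there is a constant $K$ such that $|T-y\EE_BT|\le Ky^{1/\lambda}$ with conditional probability at least $1/2$. By \eqref{eqn-ek}, this event has unconditional probability $O(y^{1/\lambda-1-\lambda})$. This proves the first bound. Summing it gives $\nu(N\ge y)\preceq y^{-\lambda}$, and the second bound follows from \eqref{eqn-irregular}. Finally $\EE T=\EE\sigma/(1-\kappa)<\infty$.
\end{proof}

By this lemma, the total variation of $\Lambda^F_x$ on an interval of length one is bounded, uniformly in the interval and in large $x$.

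\subsection{Proof of Proposition~\ref{prop-large}}

Call a vertex \emph{big} if its label has $N+\sigma\geq\delta n$, where $\delta\in(0,1/(2M))$ will be fixed in Step 1. Every subtree has total size at least one, so the subtree of a big vertex has total size at least $\delta n$.

\smallskip
\noindent\emph{Step 1: there is a big vertex.}
Choose $\eta\in(0,1)$ such that $Y:=N-1+\eta\sigma$ has negative mean. Put $y=\delta n$, $Y'=Y\wedge y$ and $h=(\log y)/(4y)$. By Lemma~\ref{lem-window}, $\EE(Y')^2\preceq y^{2-\lambda}$. Since $\lambda>5/4$, for large $n$ we have
\[
\EE e^{hY'}\le1+h\EE Y+h^2e^{hy}\,\EE(Y')^2\le1+h\big(\EE Y+O(y^{5/4-\lambda}\log y)\big)\le1 .
\]
Generate the tree in depth-first order from an i.i.d.\ sequence of labels. If $T=n$ and no vertex is big, the partial sums of the variables $Y'$ reach $\eta n-1$. By the maximal inequality for non-negative supermartingales, this has probability at most $e^{-h(\eta n-1)}$. We fix $\delta$ so small that this is $O(n^{-3})=o(n^{-1-\lambda})$.

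\smallskip
\noindent\emph{Step 2: summing over big vertices.}
The \emph{outside} of a vertex $v$ is the labelled tree with the subtree of $v$ removed and its place marked. Give each possible outside the product of the probabilities of its labels. This defines a measure $\varrho$ on a countable set. Its total mass is the expected number of vertices, $1/(1-\kappa)$. Taking the expectation of a sum over all vertices $v$ amounts to integrating the outside against $\varrho$ and letting the subtree of $v$ be an independent copy of the tree. For an outside of total size $j$, the condition $T=n$ says that this copy has total size $n-j$.

By \eqref{eqn-irregular}, we may assume that the label of a big vertex $v$ is regular. Its $N$ is then of order $n$. By \eqref{eqn-M} and \eqref{eqn-lld}, uniformly in $0\le j\le n$,
\[
\PP(\Sigma_N=n-j-\sigma)\preceq n^{-1/\lambda}\Big(1+\frac{|n-j-MN|}{n^{1/\lambda}}\Big)^{-\lambda}.
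\]
Split the values of $N$ into intervals of length $n^{1/\lambda}$ and apply Lemma~\ref{lem-window}. This shows that
\[
\PP(\text{the root is big},\ T=n-j)\preceq n^{-1-\lambda}
\]
uniformly in $j$, and that labels with $|n-j-MN|>Kn^{1/\lambda}$ contribute $O(K^{1-\lambda}n^{-1-\lambda})$.

Hence the pairs (tree with $T=n$, big vertex $v$) have total mass $O(n^{-1-\lambda})$. Moreover, given $\epsilon>0$, we can discard pairs of total mass at most $\epsilon n^{-1-\lambda}$ so that the remaining ones satisfy the following, with $K$ and the finite set independent of $n$:
\begin{equation}\label{eqn-good}
\text{the outside lies in a fixed finite set,\quad the label of $v$ is regular,\quad}|N-x|\le Kx^{1/\lambda}.
\end{equation}
For such outsides and labels, \eqref{eqn-M} and \eqref{eqn-llt} give, since $3/5<1/\lambda$,
\[
\PP(\Sigma_N=n-j-\sigma)=x^{-1/\lambda}\Big(g\Big(-M\frac{N-x}{x^{1/\lambda}}\Big)+o(1)\Big).
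\]
A label contains the frame $f\in\FF$ with probability $c_0\nu(f)$, where $c_0$ is $1/2$ or $1/(1-w)$ according to the model. Write $f_v$ for the frame at $v$. Letting $n\to\infty$ and then $\epsilon\to0$, we obtain
\begin{equation}\label{eqn-marked}
\EE\Big[\sum_{v\text{ big, regular}}F\big(N(f_v)^{-1/2}\Gamma_{f_v}\big);T=n\Big]=\frac{c_0\,x^{-1-\lambda}}{1-\kappa}\Big(\int g(-My)\,\Lambda^F_x(dy)+o(1)\Big).
\end{equation}

\smallskip
\noindent\emph{Step 3: the big frame determines the shape.}
Fix an outside and a label satisfying \eqref{eqn-good}. Divide the $N$ subtrees above $v$ into a first and a second half. Before we impose $T=n$, each half has the following properties with probability $1-o(1)$.
\begin{enumerate}
\item Every subtree has total size at most $n^{4/5}$. This follows from \eqref{eqn-tail}, as $4\lambda/5>1$.
\item The word of every subtree has height at most $n^{12/25}\log^2n$. This follows from (1) and \eqref{eqn-height}.
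\item The first $i$ of these words have $i\,\EE L+o(n)$ letters in total, uniformly in $i$. This is the law of large numbers.
\end{enumerate}
Apply \eqref{eqn-llt} to the other half. We find that the probability that one of these properties fails and $T=n$ is $o(n^{-1/\lambda})$. By Lemma~\ref{lem-window}, the pairs for which this happens have total mass $o(n^{-1-\lambda})$. We discard them too.

For the remaining pairs and large $n$, property (1) shows that $v$ is the only big vertex. The word $\omega$ is obtained from $f_v$ by filling its open slots and adding a bounded prefix and suffix. By regularity, the $i$th open slot occurs at time $i/N+o(1)$ for $\Gamma_{f_v}$. By regularity and (3), the word inserted there begins and ends at times $i/N+o(1)$ for $\Gamma_\omega$. So the time change which skips all letters not in $f_v$ is within $o(1)$ of the identity. By (2), the two paths differ by $o(n^{1/2})$ after this time change. Finally, $N/x=1+O(n^{-1/4})$ and $N^{-1/2}\|\Gamma_{f_v}\|_\infty\preceq n^{1/10}$. It follows that
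\[
F(x^{-1/2}\Gamma_\omega)=F(N^{-1/2}\Gamma_{f_v})+o(1).
\]
By Step 1, the trees with $T=n$ which do not occur in a remaining pair have probability at most $(\epsilon+o(1))n^{-1-\lambda}$. Since $\epsilon$ is arbitrary, the proposition follows from \eqref{eqn-marked}. \qed

\section{Irrationality of the exponent}\label{sec-irrational}

\begin{prop}\label{prop-irrational}
If $\theta\in(2\pi/3,3\pi/4)$ satisfies \eqref{eqn-theta}, then $\theta/\pi$ is irrational.
\end{prop}
\begin{proof}
Suppose that $\theta=\pi p/q$ with $p,q$ coprime positive integers, so $\lambda=q/p$. Write $\zeta_j=e^{2\pi i/j}$. By \eqref{eqn-theta}, $J(\theta)\in\QQ(\zeta_{4q})$.

Put $k(v)=1/\sinh(\lambda v)$ and $h=\varphi'k$. The function $h$ has period $2\pi ip$, has no real poles, and decays exponentially as $|\operatorname{Re}v|\to\infty$. Integrating $vh(v)$ around the strip $0<\operatorname{Im}v<2\pi p$ gives
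\begin{equation}\label{eqn-residue}
J(\theta)=-\frac{q}{\pi p^2}\sum_{v}\big(v\,h_{-1}(v)+h_{-2}(v)\big).
\end{equation}
Here $v$ ranges over the poles in the strip and $h_j(v)$ is the coefficient of $\epsilon^j$ in $h(v+\epsilon)$. The poles lie in $i\pi\QQ$, and the coefficients are algebraic.

The poles of $k$ are simple and lie in $i\theta\ZZ$, and $k(v\pm i\theta)=-k(v)$. The poles of $\varphi$ in the strip are the points $v_\ell=i\pi\ell$ and $v_\ell\pm i\theta$, for odd $\ell\in(0,2p)$. The function $\varphi$ has period $2\pi i$ and is even about each $v_\ell$. So
\[
\varphi'(v_\ell+\epsilon)=A\epsilon^{-3}+O(\epsilon),\qquad\varphi'(v_\ell\pm i\theta+\epsilon)=\pm B\epsilon^{-2}+O(1),
\]
where $A=-8\cot^2(\theta/2)$ and $B$ does not depend on $\ell$. Write $k(v_\ell+\epsilon)=\sum_{j\ge-1}k_{\ell,j}\epsilon^j$. The coefficients $h_{-2}(v_\ell\pm i\theta)=\mp Bk_{\ell,0}$ cancel in pairs, so
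\[
\sum_vh_{-2}(v)=A\sum_\ell k_{\ell,1}.
\]

\smallskip
\noindent\emph{Case 1: $p$ is odd.} Comparing poles and residues gives $\sum_\ell k(v_\ell+\epsilon)=(-1)^qp/\sinh(q\epsilon)$. Hence $\sum_\ell k_{\ell,1}=-(-1)^qpq/6\neq0$. By \eqref{eqn-residue}, $J(\theta)=\alpha_0+\alpha_1/\pi$ with $\alpha_0,\alpha_1$ algebraic and $\alpha_1\ne0$. This contradicts the transcendence of $\pi$.

\smallskip
\noindent\emph{Case 2: $p$ is even.} Now $q$ is odd, $k$ and $\varphi$ have no common pole, and $k(v+i\pi p)=-k(v)$. Pairing $\ell$ with $\ell+p$ gives $\sum_\ell k_{\ell,1}=0$, so the terms $h_{-2}$ in \eqref{eqn-residue} sum to zero. The two poles $v_\ell\pm i\theta$ contribute $-2i\theta Bk_{\ell,1}$ to $\sum vh_{-1}(v)$, and these contributions also sum to zero. Each pole of $k$ contributes an element of $\pi\QQ(\zeta_{4q})$. Finally,
\[
h_{-1}(v_\ell)=Ak_{\ell,2}=\tfrac i2A\lambda^2E(\pi q\ell/p),\qquad\text{where }E(\psi):=\frac2{\sin^3\psi}-\frac1{\sin\psi}.
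\]
Pairing $\ell$ with $\ell+p$ again, we see that the poles $v_\ell$ contribute $\frac\pi2pA\lambda^2V(q)$, where
\[
V(j):=\sum_{0<\ell<p,\ \ell\text{ odd}}E(\pi j\ell/p),\qquad\gcd(j,p)=1 .
\]
Thus $V(q)\in\QQ(\zeta_{4q})$. But $V(q)$ is a real element of $\QQ(\zeta_{2p})$, and $\QQ(\zeta_{4q})\cap\QQ(\zeta_{2p})=\QQ(i)$. So $V(q)$ is rational. The automorphism $\zeta_{2p}\mapsto\zeta_{2p}^j$ sends $V(q)$ to $\pm V(jq)$. Hence $|V(j)|=|V(1)|$ for every $j$ coprime to $p$.

All terms of $V(1)$ are positive. Multiplication by $j$ permutes the odd residues modulo $p$, so the terms of $V(j)$ are those of $V(1)$ up to order and sign. Therefore all terms of $V(j)$ have the same sign.

Since $p$ is even and $2/3<p/q<3/4$, we have $p\geq8$. So there is a $j$ coprime to $p$ with $1<j<p/2$. Let $\ell$ be the smallest odd integer with $j\ell>p$. Then $\ell<p$ and $j\ell<p+2j<2p$. As $E(\psi)$ has the sign of $\sin\psi$, the terms of $V(j)$ with indices $1$ and $\ell$ have opposite signs. This is a contradiction.
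\end{proof}

\section{Conclusion of the proofs}\label{sec-conclusion}

\subsection{The law of a large frame}

We first read Proposition~\ref{prop-large} backwards, in the barred model.

\begin{lem}\label{lem-deconvolve}
There are a constant $C_1>0$ and a positive constant multiple $Z$ of $\mathbf e^\theta$ such that, for each test function $F$, the measures $\Lambda^F_x$ converge vaguely to $C_1\EE F(Z)\,dy$ as $x\to\infty$. In particular, $\nu(N\geq x)\sim C_1x^{-\lambda}/\lambda$.
\end{lem}
\begin{proof}
Work in the barred model and condition on $T=n$. By Lemma~\ref{lem-tame} and \eqref{eqn-ek}, $\omega$ is $n$-tame with probability tending to one. So parametrizing its path by letters instead of rounds does not affect the limit in Lemma~\ref{lem-cone}. Thus $(n/M)^{-1/2}\Gamma_\omega$ converges in law to a multiple $Z$ of $\mathbf e^\theta$. By \eqref{eqn-ek} and Proposition~\ref{prop-large}, there is a $C_1>0$, independent of $F$, such that
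\begin{equation}\label{eqn-smoothed}
M\int g(-My)\,\Lambda^F_{n/M}(dy)\to C_1\EE F(Z).
\end{equation}

The measures $\Lambda^F_x$ have uniformly bounded variation on unit intervals, so they are vaguely precompact. Let $\Lambda$ be a limit along a sequence $x\to\infty$. For $z\in\RR$, take $n=\lfloor M(x+zx^{1/\lambda})\rfloor$. Along the same sequence, $\Lambda^F_{n/M}$ converges to the translate of $\Lambda$ by $-z$. Since $g(y)\preceq(1+|y|)^{-\lambda}$, we can pass to the limit in \eqref{eqn-smoothed}. For $\Lambda':=\Lambda-C_1\EE F(Z)\,dy$, this gives
\[
\int g(M(z-y))\,\Lambda'(dy)=0,\qquad z\in\RR .
\]
The convolution of $\Lambda'$ with any smooth compactly supported function is a bounded function satisfying the same equation. The Fourier transform of a stable density has no zeros. By Wiener's Tauberian theorem \cite[Chapter 9]{Rud}, this bounded function vanishes. Hence $\Lambda'=0$.

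Taking $F=1$ gives $\nu(x\le N<x+x^{1/\lambda})\sim C_1x^{1/\lambda-1-\lambda}$. Summing over consecutive intervals gives the last statement.
\end{proof}

\subsection{Two parallel stacks}

\begin{proof}[Proof of Theorem~\ref{thm-limit}, and of Theorem~\ref{thm-count} apart from the formula for $d_n$]
Work in the eager model. We first check \eqref{eqn-tail}. Let $\chi(y)=e^{-y}-1+y$. By \cite[Theorem 8.1.6]{BGT}, a non-negative random variable $Y$ has tail asymptotic to a positive multiple of $y^{-\lambda}$ if and only if $\EE\chi(uY)$ is asymptotic to a positive multiple of $u^\lambda$ as $u\downarrow0$. By Lemma~\ref{lem-deconvolve}, \eqref{eqn-irregular} and \eqref{eqn-M}, the variable $Y=m+N\,\EE T$ has such a tail.

Let $v=-\log\EE e^{-uT}$. Then $v\sim u\,\EE T$ and $v=1-\EE e^{-uT}+O(u^2)$. The branching property gives $\EE e^{-uT}=\EE e^{-um-vN}$ and $\EE m=(1-\kappa)\EE T$. Therefore
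\[
(1-\kappa)\,\EE\chi(uT)=\EE\chi(um+vN)+O(u^2).
\]
The ratio $(um+vN)/(uY)$ tends to one uniformly over labels, and $\chi$ is increasing on $[0,\infty)$. So the right side is asymptotic to a positive multiple of $u^\lambda$, and \eqref{eqn-tail} holds.

Proposition~\ref{prop-large} and Lemma~\ref{lem-deconvolve} now give a constant $C_2>0$ such that, for each test function $F$,
\[
\EE\big[F\big((n/M)^{-1/2}\Gamma_\omega\big);T=n\big]=C_2n^{-1-\lambda}\big(\EE F(Z)+o(1)\big).
\]
By Lemma~\ref{lem-trees}, the choice $F=1$ gives $s_n\sim C_St^{-n}n^{-1-\lambda}$, and general $F$ gives Theorem~\ref{thm-limit}.

The argument applies to every solution $\beta$ of \eqref{eqn-critical}, and shows that $\beta^{-2}=\lim s_n^{1/n}$. So the solution is unique. By Proposition~\ref{prop-beta}, the same is true for \eqref{eqn-theta}, and $\mu=1/t$.
\end{proof}

\subsection{The deque}

We will show that $\Delta$ has a simple zero at $t$. This rests on one strict inequality.

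\begin{lem}\label{lem-slope}
We have $S'(t)<2W^2(1-\beta)/\beta$.
\end{lem}
\begin{proof}
From the law of the barred labels and \eqref{eqn-barred},
\[
\EE_Bm=\frac{t\,(2W(W-1)+\Phi_z)}{(1-w)(W-1)},\qquad\EE_Bb=\frac{wW}{(1-w)(W-1)} .
\]
The ratio of these means is $\EE_BL/(2\EE_BT)$, which is less than $2r$ because $a>0$. By \eqref{eqn-param}, this rearranges to $2W^2+\Phi_z<2W(1-\beta)/\beta$.

In the eager model, the identity $\EE T=\EE m/(1-\kappa_E)$ reads $S'(t)=(2W^2+\Phi_z)/(2-2\kappa_E)$. By \eqref{eqn-kappa} and \eqref{eqn-W}, $2-2\kappa_E>1+w-2t=1/W$. The lemma follows.
\end{proof}

\begin{proof}[Proof of the formula for $d_n$]
The permutations counted by $S$ are the direct sums of the indecomposable ones among them. So $S^\bullet:=1-1/S$ has coefficients between $0$ and $s_n$. Put $h(b)=2b^2+S^\bullet(b^2)$ and
\[
U(b):=2(1-b)^2-\frac1{S(b^2)}=1-4b+h(b).
\]
A direct expansion gives $\Delta(b^2)=S(b^2)^2U(b)U(-b)$. Since $S(t)=W$, equation \eqref{eqn-critical} says that $U(\beta)=0$. Therefore
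\[
U(b)=4(\beta-b)(1-u(b)),\qquad u(b):=\frac{h(\beta)-h(b)}{4(\beta-b)} .
\]
The coefficients of $u$ are non-negative and satisfy $u_n\beta^n\preceq n^{-\lambda}$. By Lemma~\ref{lem-slope},
\[
u(\beta)=\tfrac14h'(\beta)=\beta+\frac{\beta S'(t)}{2W^2}<1 .
\]
The $n$th coefficient of $u^j$, multiplied by $\beta^n$, is at most
\[
j\,u(\beta)^{j-1}\max_{i\geq n/j}u_i\beta^i\preceq j^{1+\lambda}u(\beta)^{j-1}n^{-\lambda}.
\]
Summing the binomial series, we see that the coefficients of $(1-u)^{-1/2}$ are $O(\beta^{-n}n^{-\lambda})$.

With $z=b^2$ we have $\Delta=16t\,S^2(1-z/t)(1-u(b))(1-u(-b))$. In particular $\Delta'(t)<0$, and
\[
(\sqrt\Delta)'=\frac{H(z)}{\sqrt{1-z/t}},\qquad H(z):=\frac{\Delta'(z)\,(1-S^\bullet(z))}{8\beta\sqrt{(1-u(b))(1-u(-b))}} .
\]
Since $\lambda>1$, coefficient bounds of order $n^{-\lambda}$ are preserved by products. So $H_nt^n=O(n^{-\lambda})$. Also $H(t)<0$. The coefficients $c_n$ of $(1-z)^{-1/2}$ satisfy $c_n\sim(\pi n)^{-1/2}$, and hence
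\[
t^n[z^n](\sqrt\Delta)'=\sum_{j\le n}H_jt^jc_{n-j}\sim H(t)(\pi n)^{-1/2}.
\]
Here dominated convergence applies to the terms $j\le n/2$, and the other terms sum to $O(n^{1/2-\lambda})=o(n^{-1/2})$. Thus the coefficients of $-z\sqrt\Delta$ are asymptotic to a positive multiple of $t^{-n}n^{-3/2}$. The other terms of $2D$ in Lemma~\ref{lem-deque} have coefficients $O(t^{-n}n^{-1-\lambda})$, which is of smaller order.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-dfinite}}

By Proposition~\ref{prop-irrational}, $\lambda=\pi/\theta$ is irrational.

We use the following consequence of theorems of Andr\'e, Chudnovsky--Chudnovsky and Katz; see \cite{Gar,BRS}. A D-finite power series with integer coefficients and positive radius of convergence satisfies a linear differential equation whose singular points are all regular, with rational exponents. As $z\uparrow t$, such a series with radius $t$ is therefore a finite sum of terms
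\[
(t-z)^\alpha\log^j(t-z)\,f(z),\qquad\alpha\in\QQ,\quad j\in\ZZ_{\geq0},\quad f\text{ analytic at }t .
\]
Let $\mathcal K$ be the field of quotients of such sums. It is closed under differentiation. Each of its non-zero elements is asymptotic to a constant times $(t-z)^\alpha\log^j(t-z)$ for some $\alpha\in\QQ$ and $j\in\ZZ$.

By Lemma~\ref{lem-deque}, $S$ is a rational function of $z$ and $D$. So if either $S$ or $D$ were D-finite, we would have $S''\in\mathcal K$. But Theorem~\ref{thm-count} shows that $S''(z)$ is asymptotic to a positive multiple of $(t-z)^{\lambda-2}$ as $z\uparrow t$. This is impossible because $\lambda$ is irrational. \qed

\end{document}
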